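# Bounded attracting and parabolic basins of entire functions are Jordan domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every bounded attracting or parabolic Fatou component of an entire function is bounded by a Jordan curve of zero area. No assumption is made on singular values, growth or critical recurrence. This answers a question of Martí-Pete, Rempe and Waterman for all bounded invariant components other than Siegel discs. The theorem is local, and also applies to rational maps.

## 1. Introduction

Martí-Pete, Rempe and Waterman ask [MRW, §1]:

> Let $f$ be an entire function and suppose that $U$ is a bounded invariant Fatou component of $f$. Must $\partial U$ be a simple closed curve?

Such a component is an attracting basin, a parabolic basin or a Siegel disc.

**Previous results.** For attracting and parabolic basins of polynomials, the answer is yes by the theorem of Roesch and Yin [RY]. By straightening, this also covers basins of polynomial-like restrictions.

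For transcendental functions, the known general results need expansion. They cover hyperbolic maps [Mo, BFR] and strongly geometrically finite maps [ARS]; see [BM, P, BFJK] for related results under restrictions on the postsingular set. Without expansion, the best result I know is that of Qiu and Wang [QW]. They treat the family $ae^z+be^{-z}$ when the postcritical set is bounded. The obstacle in general is that there are no equipotentials, and possibly no rays, from which to build a puzzle.

**New results.**

**Theorem 1.** Let $f$ be a non-affine entire function. Let $U$ be a bounded Fatou component that is, or is eventually mapped into, an attracting or parabolic periodic component. Then $\partial U$ is a Jordan curve of zero area.

I do not know an earlier proof of the area statement, even for polynomials. Theorem 1 follows from a local theorem.

**Theorem 2.** Let $U\subset\mathbb C$ be a bounded domain, and let $K$ be the union of $\overline U$ and the bounded components of its complement. Let $f$ be holomorphic near $K$ and map $U$ properly onto itself. Suppose that $f^n\to p_0$ on $U$, where either

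* $p_0\in U$, or
* $p_0\in\partial U$ is a fixed point of multiplier $1$, and the orbits in $U$ enter an attracting petal contained in $U$.

Then $\partial U$ is a Jordan curve of zero area.

**Corollary 3.** Let $U$ be an attracting or parabolic periodic Fatou component of $f$.

(a) If $f$ is transcendental entire, then $U$ is a Jordan domain in $\hat{\mathbb C}$ if and only if it is bounded.

(b) If $f$ is rational, then $U$ is a Jordan domain if and only if $\hat{\mathbb C}\setminus\overline U$ is nonempty and connected.

Siegel discs are not treated here. By Chéritat's examples [C], Theorem 2 has no analogue for them.

**Method.** We follow the scheme that Yin and Zhai [YZ] use for Cantor Julia sets. Either an orbit reaches a fixed scale with bounded degree, or it enters a Kozlovski–Shen–van Strien nest [KSS]. The collars of this nest have definite modulus and avoid the recurrent critical orbits, so first-entry maps carry bounded geometry back to the orbit. As in [QY, KvS], the moduli are bounded using the Kahn–Lyubich inequalities.

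Three ingredients replace the missing puzzle.

1. We extend $f$ to a quasiregular branched covering. Its failure to be holomorphic changes capacities only by an *additive* error, bounded by harmonic measure (§5).
2. A greedy construction of the nest bounds the degree and the total error at the same time (§6).
3. The bounds are proved for a thickening of $\partial U$. This forces small pullbacks to stay where the extension is holomorphic (§7).

## 2. Capacity

Write $\mathcal E(u)=\int|\nabla u|^2$. For a compact subset $E$ of an open set $Y$, let $\operatorname{cap}(E,Y)$ be the infimum of $\mathcal E(v)$ over *test functions*. These are the continuous $W^{1,2}$ functions $0\le v\le 1$ that have compact support in $Y$ and equal $1$ near $E$. A subscript, as in $\operatorname{cap}_\sigma$, specifies another conformal structure.

Suppose $Y$ is a conformal disc and $E$ is a nondegenerate continuum. Then $\operatorname{cap}(E,Y)$ is the reciprocal of the modulus of the annulus between $E$ and $\partial Y$. It equals $\mathcal E(u)$, where the *potential* $u$ is $1$ on $E$, harmonic off $E$, and $0$ on $\partial Y$. Every test function $v$ satisfies $\mathcal E(v)=\mathcal E(u)+\mathcal E(v-u)$. Points have capacity zero.

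We use three known results. Distances in the plane are Euclidean.

**Teichmüller's estimate.** If $E\subset\mathbb C$ and $E'\subset\hat{\mathbb C}$ are disjoint continua with $\operatorname{cap}(E,\hat{\mathbb C}\setminus E')\le b$, then
$$\min(\operatorname{diam}E,\operatorname{diam}E')\le C(b)\operatorname{dist}(E,E').$$

**Quasi-Additivity Law [KL].** Let $A_1,\dots,A_m$ be disjoint closed smooth Jordan discs in a conformal disc $Y$. Then either $\sum_i\operatorname{cap}(A_i,Y)\le C(m)$, or
$$\Big(\sum_i\operatorname{cap}(A_i,Y)\Big)^2\le 2\operatorname{cap}\Big(\bigcup_iA_i,\,Y\Big)\sum_i\operatorname{cap}\Big(A_i,\,Y\setminus\bigcup_{k\ne i}A_k\Big).$$

**Covering Lemma ([KL]; see also [D]).** Let $h:\tilde Y\to Y$ be a proper holomorphic map of degree at most $D$ between conformal discs. Let $A\Subset A'\Subset\tilde Y$ and $B\Subset B'\Subset Y$ be Jordan discs. Suppose $h:A\to B$ and $h:A'\to B'$ are proper, the latter of degree at most $e$. Then for $0<\eta\le1$,
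$$\operatorname{cap}(\overline A,\tilde Y)\le\max\{\eta\operatorname{cap}(\overline B,B'),\ 2e^2\eta^{-1}\operatorname{cap}(\overline B,Y),\ C(\eta,D)\}.$$

## 3. Angles on the boundary

In §§3–8 we assume the hypotheses of Theorem 2. Put $\Omega=\hat{\mathbb C}\setminus K$. Let $G$ be the Green function of $\Omega$ with pole at $\infty$, extended by $0$ on $K$.

Properness gives $f(\partial U)\subset\partial U$, and the maximum principle gives $f(K)\subset K$. Let $\hat U$ be the component of $\operatorname{int}K$ containing $U$. It is forward invariant, and $f^n\to p_0$ on it by Vitali's theorem.

Every orbit in $\hat U$ enters $U$. This is clear if $p_0\in U$. In the parabolic case $p_0\notin\hat U$, since otherwise $p_0$ would be attracting. By connectedness, all orbits in $\hat U$ then converge along the same attracting direction, so they enter the petal. As $\partial U$ is forward invariant, $\hat U=U$. Thus $U$ is simply connected and $\partial K=\partial U$.

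Let $\varphi:\mathbb D\to U$ be a Riemann map. Then $\beta=\varphi^{-1}f\varphi$ is a finite Blaschke product, and the hyperbolic distance between consecutive points of an orbit tends to zero. Hence $\beta$ has degree $d\ge2$, and its Denjoy–Wolff point is either in $\mathbb D$ or doubly parabolic. So its Julia set is the unit circle, on which $\beta$ is topologically conjugate to
$$\tau(t)=dt\quad\text{on }\mathbb T=\mathbb R/\mathbb Z .$$
We identify $\partial\mathbb D$ with $\mathbb T$ by this conjugacy. "Preperiodic" includes periodic.

Call $t$ *biaccessible* if the image of the radius at $t$ lands at a point accessible from $\Omega$.

**Lemma 4.**

(a) Preperiodic biaccessible angles are dense in $\mathbb T$.

(b) The map $\varphi^{-1}$ extends continuously to $\Pi:\overline U\to\overline{\mathbb D}$. The *fibres* $F_t=\Pi^{-1}(t)$, $t\in\mathbb T$, are continua, and $f(F_t)\subset F_{\tau t}$.

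(c) The boundary of each bounded component of $\mathbb C\setminus\overline U$ lies in one fibre.

*Proof. Step 1: distinct rays land at distinct points.* Two rays landing at $p$ would bound a Jordan domain in $\operatorname{int}K$, whose closure meets $\partial U$ only at $p$. One of the two sectors between the radii is mapped into this domain. Then $\varphi$ has boundary value $p$ on a whole arc, which is impossible.

*Step 2: periodic rays land.* Let $t$ be a repelling periodic point of $\beta$, of period $k$. There are infinitely many such points. Linearization gives a curve $\gamma:[0,\infty)\to\mathbb D$ ending at $t$, with $\beta^k\gamma(s+1)=\gamma(s)$, whose pieces $\gamma[s,s+1]$ have bounded hyperbolic length.

The Euclidean diameters of $\varphi\gamma[s,s+1]$ tend to zero. So the limit set of $\varphi\gamma$ is a connected set of fixed points of $f^k$, hence a single point $p_t$. By Lindelöf's theorem the ray lands there too. The point $p_t$ is not attracting, because $f^k$ pushes the curve away from it. By the Snail Lemma [Mi] for the local inverse, it is repelling or has multiplier $1$.

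*Step 3: parabolic landing points.* Suppose $p_t\ne p_0$ is parabolic. An attracting petal at $p_t$ is disjoint from $\overline U$. If it lies in $\Omega$, then $t$ is biaccessible.

Otherwise it lies in a bounded component $H$ of $\mathbb C\setminus\overline U$. This component is simply connected, and $f^k$ maps it properly to itself with hyperbolic steps tending to zero. So $H$ contains a critical point of $f^k$. Hence the cycle of $p_t$ attracts a critical point of $f$ lying in $K$. This can happen for only finitely many cycles.

*Step 4: repelling landing points.* We adapt the argument of Eremenko and Levin [EL]. The function $G\circ f^k$ is subharmonic near $K$ and vanishes on $K$. By the maximum principle, $G\circ f^k\le C_0G$ near $K$, for some $C_0>1$.

Let $v$ be $G$ written in a small linearizing chart $\overline{\mathbb D}$ at $p_t$, and let $\lambda$ be the multiplier. Then $v(z/\lambda)\ge v(z)/C_0$, so $O=\{v>0\}\cap\mathbb D$ satisfies $O/\lambda\subset O$. Choose $z_0\in O$, and let $O_n$ be the component of $O$ containing $z_n=\lambda^{-n}z_0$.

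If $O_i=O_j$ for some $i<j$, join $z_i$ to $z_j$ in $O$. The images of this path under the powers of $\lambda^{i-j}$ form a path in $O$ tending to $0$. So $t$ is biaccessible.

Suppose instead that the $O_n$ are distinct. Each reaches $\partial\mathbb D$, by the maximum principle. Let $\vartheta_i(r)$ be the angular measure of $O_i\cap\{|z|=r\}$. For large $n$ and $i\ge n$, the Carleman–Tsuji estimate [T] gives
$$v(z_i)\le C\exp\Big(-\pi\int_{2|z_n|}^{1/2}\frac{dr}{r\vartheta_i(r)}\Big).$$
Disjointness gives $\sum_{i=n}^{n+N-1}1/\vartheta_i\ge N^2/2\pi$. Taking geometric means,
$$C_0^{-n-N}v(z_0)\le C(4|z_n|)^{N/2}.$$
This fails as $n\to\infty$ if $|\lambda|^{N/2}>C_0$.

*Step 5: separation.* By Steps 1–4, some periodic angle is biaccessible. If $\tau t$ is biaccessible, then so is $t$. Indeed, both access curves lift to landing curves, and the lift of the outer one stays in $\Omega$ because $f(K)\subset K$. This proves (a).

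Two biaccessible rays, joined by an arc in $\Omega$, form a Jordan curve that meets $\partial U$ only at the two landing points. It separates the images of the two sectors between the radii. So the prime end impressions of two angles on opposite sides can meet only at those landing points. Using a second, disjoint pair of rays and Step 1, we see that distinct angles have disjoint impressions. Impressions are continua, cover $\partial U$ and vary upper semicontinuously, so (b) follows.

A bounded component of $\mathbb C\setminus\overline U$ lies on one side of each of these Jordan curves. This gives (c). ∎

To prove that $\partial U$ is a Jordan curve, it suffices to show that every fibre is a point. If $F_{\tau t}$ is a point, then so is the connected set $F_t$. We may therefore replace an angle by any of its iterates.

## 4. A quasiregular model and its pieces

**Lemma 5.** There are a quasiregular map $g:\hat{\mathbb C}\to\hat{\mathbb C}$ and closed Jordan discs $\Delta_0\subset U$ and $\infty\in\Delta_\infty\subset\Omega$ such that:

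* $g=f$ near $\partial U$, the map $g:U\to U$ is proper, and $g^{-1}(\infty)=\{\infty\}$;
* $g(\Delta_0)\subset\Delta_0$ and $g(\Delta_\infty)\subset\Delta_\infty$;
* all critical values of $g$ lie in $\Delta_0\cup\Delta_\infty\cup(K\setminus U)$.

*Proof.* Take $s>0$ small, so that $f'\ne0$ on $\{s\le G\le2s\}$. Let $\chi$ be smooth, with $\chi=0$ on $\{G\le s\}$ and $\chi=1$ on $\{G\ge2s\}$. By Runge's theorem there is a polynomial $P$ so close to $f$ that $g_0=(1-\chi)f+\chi P$ is quasiregular.

Put $\Delta_0=\varphi(\{|z|\le\frac12\})$ and $\Delta_\infty=\{G\ge R\}$, with $R$ so large that $g_0(\Delta_\infty)\subset\Omega$. Choose a diffeomorphism $h$ that fixes $\infty$ and is the identity outside a compact subset of $U\cup\Omega$. Require that it send $g_0(\Delta_0)$ and the critical values of $g_0$ in $U$ into $\Delta_0$. Require likewise that it send $g_0(\Delta_\infty)$ and the critical values in $\Omega$ into $\Delta_\infty$. Radial maps in the uniformizing coordinates do this. Set $g=h\circ g_0$. ∎

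Since $g^{-1}(\infty)=\{\infty\}$, the preimage of a continuum containing $\infty$ is connected.

Fix a compact set $S_0\supset\Delta_0\cup\Delta_\infty$ outside which $g$ is holomorphic. We take it to be a finite union of closed Jordan discs in $\hat{\mathbb C}\setminus\partial U$, at most one in each component. Let $S$ be a compact neighbourhood of $S_0$ disjoint from $\partial U$.

Fix preperiodic biaccessible angles $\alpha_1\ne\alpha_2$. Let $\Gamma_i$ consist of $\Delta_0$, $\Delta_\infty$ and an arc joining them. The arc follows the ray at $\alpha_i$ to its landing point and then continues in $\Omega$.

Fix $0<\delta_0<1/(2d)$ with $4\delta_0\le\operatorname{dist}(\alpha_1,\alpha_2)$. An arc of $\mathbb T$ is *short* if its length is at most $\delta_0$.

### Thickening the boundary

Let $M\subset\mathbb T$ be either empty or an infinite minimal set of $\tau$. It will be specified in §6. It contains no preperiodic angle. Put $F_M=\bigcup_{t\in M}F_t$, and choose $\varepsilon>0$ such that:

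* $\operatorname{dist}(\partial U,S)>2\varepsilon$ and $\operatorname{dist}(F_M,\Gamma_1\cup\Gamma_2)>2\varepsilon$;
* every critical point of $g$ within $2\varepsilon$ of $F_M$ lies in $F_M$;
* $\operatorname{dist}(F_s,F_t)>2\varepsilon$ whenever $\operatorname{dist}(s,t)\ge1/(2d)$.

For $t\notin M$ put $\Lambda_t=F_t$. For $t\in M$ let $\Lambda_t$ be the component containing $F_t$ of
$$\{z:\operatorname{dist}(g^nz,F_{\tau^nt})\le\varepsilon\text{ for all }n\ge0\}.$$
Write $\Lambda_I=\bigcup_{t\in I}\Lambda_t$ and $\Lambda=\Lambda_{\mathbb T}$. Then $g(\Lambda_t)\subset\Lambda_{\tau t}$ and $\Lambda\cap S=\emptyset$.

The continua $\Lambda_t$ are pairwise disjoint, because any two distinct angles are at some time $1/(2d)$ apart. If $t_k\to t$, every Hausdorff limit of the $\Lambda_{t_k}$ lies in $\Lambda_t$. Indeed, for $t_k\in M$ such a limit is a continuum that meets $F_t$ and satisfies the defining inequalities.

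So $\Lambda$ is compact, and the *angle map* $\Lambda\to\mathbb T$ is continuous with connected fibres. In particular $\Lambda$, and $\Lambda_I$ for every arc $I$, are connected.

From now on, constants may depend on all these choices. Further dependence is indicated in parentheses.

### Pieces

Given a short open arc $J$, choose $\Gamma=\Gamma_i$ with $\operatorname{dist}(\alpha_i,J)\ge\delta_0$. Let $X(J)$ be the component of $\hat{\mathbb C}\setminus(\Gamma\cup\Lambda_{\mathbb T\setminus J})$ containing $\Lambda_J$.

A *chain* is a sequence $J_0,\dots,J_n=J$ in which $J_j$ is a component of $\tau^{-1}(J_{j+1})$. For $I\subset J$, write $I_j$ for the corresponding subset of $J_j$. Let $X_j$ be the component of $g^{-(n-j)}(X(J))$ containing $\Lambda_{J_j}$.

**Lemma 6.** Each $X_j$ is a conformal disc disjoint from $\Delta_0\cup\Delta_\infty$, and $X_j\cap\Lambda=\Lambda_{J_j}$. There is a finite set $\Sigma\subset\mathbb T$, independent of the chain, such that $g:X_j\to X_{j+1}$ is a homeomorphism unless $J_j$ meets $\Sigma$.

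*Proof.* Put $k=n-j$. The set $\Gamma\cup\Lambda_{\mathbb T\setminus J}$ is a continuum containing $\infty$, so its preimages are connected. Hence $X_j$ is simply connected. It misses $\Delta_0\cup\Delta_\infty$ because this set is forward invariant.

Let $A=g^{-k}(\hat{\mathbb C}\setminus\Gamma)$ and $A'=g^{-k}(U)$. The complement of $A\cup A'$ is the connected set $g^{-k}(\Gamma\setminus U)$, so $H_1(A\cup A')=0$. By Mayer–Vietoris, the map $H_0(A\cap A')\to H_0(A)\oplus H_0(A')$ is injective. Now $U$ is a component of $A'$. So if $P$ is the component of $A$ containing $X_j$, then $P\cap U$ is connected.

The map $\hat g=\varphi^{-1}g\varphi$ extends to a branched covering of $\overline{\mathbb D}$, equal to $\tau$ on $\mathbb T$. The set $Q=\overline{\mathbb D}\setminus\Pi(\Gamma\cap\overline U)$ is simply connected and contains no critical value of $\hat g^k$. So $\varphi^{-1}(P\cap U)$ lies in a component $Q'$ of $\hat g^{-k}(Q)$ on which $\hat g^k$ is injective.

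If $z\in X_j\cap\partial U$, then $\Pi(z)\in\overline{Q'}$ and $\tau^k\Pi(z)\in J\subset Q$. Hence $\Pi(z)\in Q'$. In particular $J_j\subset Q'$. Since $\tau^k$ already maps $J_j$ onto $J$, injectivity gives $\Pi(z)\in J_j$ for every such $z$.

If $X_j$ meets $\Lambda_t$, then $\tau^kt\in J$. So $X_j$ contains the connected set $\Lambda_t\supset F_t$, and $t\in J_j$.

Finally, a proper branched covering between discs with no critical values is a homeomorphism. A critical value in $X_{j+1}$ lies either in a fibre or in a bounded component $H$ of $\mathbb C\setminus\overline U$. In the second case $X_{j+1}$ meets $\partial H$, which lies in one fibre. In both cases the angle of that fibre belongs to $J_{j+1}$. Let $\Sigma$ be the $\tau$-preimage of these finitely many angles. ∎

## 5. Transporting capacity

Finitely many components $O$ of $\hat{\mathbb C}\setminus\Lambda$ meet $S$, and they are simply connected. In each, fix a base point in $S$, and push its harmonic measure to $\mathbb T$ by the angle map. Add these measures and the counting measure on $\Sigma$. Normalize the sum to a probability measure $\nu$.

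The **cost** of a chain is
$$\sum_{j<n}\nu(J_j).$$
By Lemma 6, if the cost is at most $L$, then $g^n:X_0\to X_n$ has degree at most some $D(L)$.

Let $\sigma$ denote the standard conformal structure. The next lemma shows that the cost also controls the effect of the dilatation of $g$.

**Lemma 7.** Let $Y\subset\mathbb C$ be a conformal disc with $Y\cap\Lambda\subset\Lambda_J$. Let $h:\tilde Y\to Y$ be a proper holomorphic map of degree at most $D$ from a conformal disc. Let $E\subset\tilde Y$ be a continuum with $h(E)\subset\Lambda$. Then:

(a) $\operatorname{cap}(E,\tilde Y)\le\operatorname{cap}_{(g\circ h)^*\sigma}(E,\tilde Y)+CD\,\nu(J)$;

(b) if $h$ is the identity, $\operatorname{cap}(E,Y\setminus S_0)\le\operatorname{cap}(E,Y)+C\nu(J)$.

*Proof.* We may assume that $E$ is nondegenerate. Let $u$ be its potential in $\tilde Y$. Define
$$\psi(z)=\sum_{h(y)=z}u(y)^2$$
on $Y$, counting multiplicity, and put $\psi=0$ elsewhere. By properness, $\psi$ is continuous on the sphere. Since $h(E)\subset\Lambda$, it is subharmonic off $\Lambda$. There its Laplacian dominates the push-forward of the measure $2|\nabla u|^2$. On $\Lambda$ we have $\psi\le D\,\mathbf 1_{\Lambda_J}$.

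For $z\in S\cap O$, the Poisson–Jensen formula and Harnack's inequality give
$$\psi(z)+\frac1{2\pi}\int_OG_O(z,\cdot)\,\Delta\psi\ \le\ D\,\omega_O(z,\Lambda_J)\ \le\ CD\,\nu(J).$$
Here $G_O$ and $\omega_O$ are the Green function and harmonic measure of $O$. The function $G_O$ has a positive lower bound on $(S\cap O)^2$. With $\tilde S=h^{-1}(S)$, it follows that
$$\sup_{\tilde S}u^2+\int_{\tilde S}|\nabla u|^2\le CD\,\nu(J).\tag{1}$$

For (b), multiply $u$ by a fixed smooth cutoff that is $0$ near $S_0$ and $1$ off $S$, and apply (1).

For (a), let $\kappa>1$ bound the dilatation of $g$. We use the elementary inequality
$$(1-\kappa^{-1})|a+b|^2\le|a|^2+(\kappa-1)|b|^2.$$
The two conformal structures agree off $\tilde S$. So every test function $v$ satisfies
$$\begin{aligned}\mathcal E_{(g\circ h)^*\sigma}(v)&\ge\mathcal E(v)-(1-\kappa^{-1})\int_{\tilde S}|\nabla v|^2\\&\ge\mathcal E(u)+\mathcal E(v-u)-\int_{\tilde S}|\nabla(v-u)|^2-(\kappa-1)\int_{\tilde S}|\nabla u|^2\\&\ge\mathcal E(u)-CD\,\nu(J).\qquad\blacksquare\end{aligned}$$

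Put $\sigma_j=(g^j)^*\sigma$. Given a chain of cost at most $L$, apply (a) to $h=g^j:(X_0,\sigma_j)\to X_j$ and sum over $j<n$. For every continuum $E\subset\Lambda_{J_0}$ we get
$$\operatorname{cap}(E,X_0)\le\operatorname{cap}_{\sigma_n}(E,X_0)+C(L).\tag{2}$$
The error does not depend on $n$, although the dilatation of $g^n$ may be unbounded.

For a closed arc $I$ in a short open arc $J$, define
$$W(I,J)=1+\operatorname{cap}(\Lambda_I,\hat{\mathbb C}\setminus\Lambda_{\mathbb T\setminus J}).$$
This quantity increases with $I$ and decreases with $J$. By uniform continuity of the angle map, $W(I,J)\le C(c)$ whenever $\operatorname{dist}(I,\mathbb T\setminus J)\ge c$. For the same reason, $\operatorname{diam}\Lambda_{\mathbb T\setminus J}$ is bounded below. So Teichmüller's estimate gives
$$W(I,J)\le b\quad\Longrightarrow\quad\operatorname{diam}\Lambda_I\le C(b)\operatorname{dist}(\Lambda_I,\Lambda_{\mathbb T\setminus J}).\tag{3}$$

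As $t\to\theta$, the sets $\Lambda_t$ accumulate only on $\Lambda_\theta$. Hence (3) yields the following.

**Criterion.** If there are pairs $\theta\in I\subset J$ with $J$ arbitrarily short and $W(I,J)$ bounded, then $\Lambda_\theta$ is a point.

**Proposition 8.**

(a) For a chain of cost at most $L$, we have $W(I_0,J_0)\le C(L)W(I,J)$.

(b) Suppose in addition that $I\subset J'\subset J$, with $J'$ an open arc, and that the chain $(J'_j)$ has cost at most $\ell$. Then for $0<\eta\le1$,
$$W(I_0,J_0)\le C\eta\,W(I,J')+C(\ell)\eta^{-1}W(I,J)+C(\eta,L).$$

(c) Let $I^i\subset J^i\subset I\subset J$ for $1\le i\le m$, with the $J^i$ pairwise disjoint. If $W(I,J)\le b$ and all $W(I^i,J^i)\le b$, then
$$\min_iW(I^i,J)\le2b/\sqrt m+C(m).$$

*Proof.* For each $i\in\{1,2\}$, fix a smooth cutoff that vanishes near $\Gamma_i$ and equals $1$ near every $\Lambda_t$ with $\operatorname{dist}(t,\alpha_i)\ge\delta_0$. Multiplying test functions by it shows that
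$$\operatorname{cap}(\Lambda_I,X(J))\le CW(I,J).\tag{4}$$
By Lemma 6 and (2),
$$W(I_0,J_0)\le\operatorname{cap}_{\sigma_n}(\Lambda_{I_0},X_0)+C(L).\tag{5}$$

(a) Pulling back test functions by $g^n$ bounds the capacity in (5) by $D(L)\operatorname{cap}(\Lambda_I,X(J))$. Now use (4).

(b) Use the same $\Gamma$ for $J'$ and $J$, so that $X(J')\subset X(J)$. Choose Jordan discs $\Lambda_I\subset B\Subset B'\Subset X(J')$ whose boundaries avoid the critical values of $g^n$. Take $B$ close to $\Lambda_I$ with its holes filled, and $B'$ close to $X(J')$. By (4), we can arrange that
$$\operatorname{cap}(\overline B,B')\le CW(I,J'),\qquad\operatorname{cap}(\overline B,X(J))\le CW(I,J).$$
Let $A\subset A'$ be the components of their $g^n$-preimages containing $\Lambda_{I_0}$. The degree of $A'\to B'$ is at most $D(\ell)$. Apply the Covering Lemma to the holomorphic map $g^n:(X_0,\sigma_n)\to X(J)$, and then (5).

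(c) Let $Y$ be the component of $\hat{\mathbb C}\setminus\Lambda_{\mathbb T\setminus J}$ containing $\Lambda_J$. It is a conformal disc. Fill the holes of each $\Lambda_{I^i}$ in $Y$. The connected set $\Lambda_{\mathbb T\setminus I^i}$ lies outside the $i$-th filled set, so the filled sets are pairwise disjoint.

Take test functions of energy at most $b$ for $W(I,J)$ and for each $W(I^i,J^i)$. Each is constant near every $\Lambda_{I^k}$. Making it constant on the holes does not increase its energy. So sufficiently small smooth disc neighbourhoods $A_i$ of the filled sets satisfy
$$\operatorname{cap}\Big(\bigcup_i A_i,Y\Big)\le b,\qquad\operatorname{cap}\Big(A_i,Y\setminus\bigcup_{k\ne i}A_k\Big)\le b.$$
The Quasi-Additivity Law gives $\sum_i\operatorname{cap}(A_i,Y)\le b\sqrt{2m}+C(m)$. ∎

## 6. The nest

### Preperiodic angles

Let $a$ be preperiodic. For $0<|t|\le t_0=\delta_0/4$, put
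$$I(t)=a+t\,[1,2],\qquad J(t)=a+t\,(\tfrac12,4).$$
Iterate this pair until $t_0/d<d^n|t|\le t_0$. The resulting chain has bounded cost. Indeed, $a$ has a finite orbit, and the arcs attached to any one point of that orbit overlap at most three times. For the final pair, the inner arc has length bounded below, and so does its distance from the complement of the outer arc. By Proposition 8(a), $W(I(t),J(t))$ is bounded.

**Lemma 9.** Fibres of preperiodic angles are points.

*Proof.* Take $M=\emptyset$. We may assume that $\tau^ka=a$. By (3), $\operatorname{diam}\Lambda_{I(t)}\to0$ as $t\to0$. Hence $\operatorname{diam}\Lambda_{a+t[1,d^k]}\to0$. This set contains both $F_{a+t}$ and $f^k(F_{a+t})$. So every point of $F_a$ that is a limit of points of other fibres is fixed by $f^k$.

Every point of $F_a$ is such a limit. Indeed, points accessible from $U$ are dense in $\partial U$, and $F_a$ contains at most one of them by Lindelöf's theorem. Thus $F_a$ is a connected set of fixed points of $f^k$, hence a point. ∎

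### Words

We use base-$d$ expansions. For a finite word $w$, let $[w]$ be the open cylinder arc of angles beginning with $w$. All words whose cylinders we use are long enough that these arcs are short.

If $z$ ends with $w$, the chain from $[z]$ to $[w]$ has cost
$$\Phi(z,w)=\sum\{\nu[z']:\ z'\text{ a suffix of }z,\ |z'|>|w|\}.$$
If $z$ ends with $y$ and $y$ ends with $w$, then $\Phi(z,w)=\Phi(z,y)+\Phi(y,w)$.

Suppose $w$ occurs in $z$ only as a suffix and possibly as a prefix. Then the cylinders in the sum are pairwise disjoint, since an inclusion between two of them would give another occurrence of $w$. So in this case
$$\Phi(z,w)\le1.\tag{6}$$

A *return word* of $w$ is a word in which $w$ occurs exactly twice, as a prefix and as a suffix. If $z$ ends with $w$, and $wv_1,\dots,wv_k$ are distinct return words of $w$, then
$$\sum_{i=1}^k\Phi(zv_i,w)\le\Phi(z,w)+k.\tag{7}$$
To see this, note that no $v_i$ is a prefix of another. So for each suffix $z'$ of $z$ longer than $w$, the arcs $[z'v_i]$ are disjoint subarcs of $[z']$. The remaining terms add up to $\sum_i\Phi(wv_i,w)\le k$.

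### Shallow and persistent angles

Fix an angle $\theta$ that is not preperiodic. If its limit set $\omega(\theta)$ is minimal, take $M=\omega(\theta)$. This set is infinite because $\tau$ is expanding. Otherwise take $M=\emptyset$.

Call $\theta$ **shallow** if there are constants $L,c>0$, arbitrarily long chains of cost at most $L$, and closed arcs $I\subset J=J_n$, such that
$$\theta\in I_0,\qquad|I|\ge c,\qquad\operatorname{dist}(I,\mathbb T\setminus J)\ge c.$$
By Proposition 8(a) and the Criterion, $\Lambda_\theta$ is then a point.

**Lemma 10.** Suppose that, for some fixed word $w$, the expansion of $\theta$ contains arbitrarily long words $z$ ending with $w$ and satisfying $\Phi(z,w)\le2$. Then $\theta$ is shallow.

*Proof.* Take the prefix of $\theta$ ending at the first occurrence of $z$. By (6), it gives a chain to $[w]$ of cost at most $3$. Let $\theta'\in[w]$ be the image of $\theta$.

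If $\theta'=a+t$ is close to an endpoint $a$ of $[w]$, then $\theta'\in I(t)\subset J(t)\subset[w]$. Since $a$ is preperiodic, the chain of $J(t)$ continues at bounded cost to a pair of definite size, as above. Otherwise, take $J=[w]$ and let $I$ be an arc of fixed small length about $\theta'$. ∎

Suppose $\omega(\theta)$ is not minimal, and choose a proper minimal subset of it. The orbit of $\theta$ makes infinitely many visits to some cylinder whose closure misses that subset. The gaps between these visits are unbounded. By (6) and Lemma 10, $\theta$ is shallow.

Now let $M=\omega(\theta)$. A *word of $M$* is a word occurring in the expansion of a point of $M$. It occurs with bounded gaps in every point of $M$, and it also occurs in $\theta$. By Lemma 10, $\theta$ is shallow unless it is **persistent**, in the following sense:

> For each word $y$ of $M$, only finitely many words $z$ of $M$ end with $y$ and satisfy $\Phi(z,y)\le2$.

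Assume that $\theta$ is persistent for the rest of this section and in §7.

**Lemma 11 (free collars).** Every word $y$ of $M$ is a suffix of a word $w$ of $M$ such that $\Phi(w,y)\le2$ and
$$M\cap[w]\subset[w^+],$$
where $w^+=wv$ for some return word $yv$ of $y$.

*Proof.* Start with $z=y$. Consider the words $zv$ of $M$ for which $yv$ is a return word of $y$. There is at least one. If there is exactly one, stop.

If there are $k\ge2$, then by (7) one of them satisfies
$$\Phi(zv,y)\le\Phi(z,y)/k+1\le2.$$
Replace $z$ by this word and repeat. By persistence, the process stops. ∎

For a word $w$ of $M$, let $r(w)$ and $R(w)$ be the least and greatest values of $|v|$ over its return words $wv$ in $M$. Since $M$ contains no periodic angle, $r(w)\to\infty$ as $|w|\to\infty$, and runs of a single digit in $M$ have bounded length.

Moreover $R(w)>|w|/2$. Otherwise $w$ has a period $p\le|w|/2$, and consecutive occurrences of $w$ overlap in at least $p$ letters. Every point of $M$ would then be preperiodic.

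Choose a word $y_0$ of $M$ such that $r(y_0)$ exceeds the length of every run of a single digit. Let $w_n$ and $w_n^+$ be given by Lemma 11 for $y_n$. Let $y_{n+1}$ be a longest return word of $w_n$ in $M$. Then $|y_{n+1}|=|w_n|+R(w_n)$ and $r(y_{n+1})\ge R(w_n)$. Therefore
$$\begin{gathered}\Phi(y_{n+1},y_n)\le3,\qquad|y_{n+1}|\ge\tfrac32|y_n|,\\ r(y_{n+1})\ge\tfrac13|y_{n+1}|,\qquad R(y_n)\le R(w_n)\le|y_{n+1}|.\end{gathered}\tag{8}$$

Write $W\langle zv,z\rangle=W(\overline{[zv]},[z])$. This is defined whenever $zv$ is a word of $M$ and $|v|\ge r(y_0)$, since then $\overline{[zv]}\subset[z]$.

**Proposition 12 (a priori bounds).** $\sup_nW\langle w_n^+,w_n\rangle<\infty$.

*Proof.* Let $a_n$ be the maximum of $W\langle y_nv,y_n\rangle$ over the finitely many return words $y_nv$ in $M$. By Proposition 8(a),
$$W\langle w_n^+,w_n\rangle\le Ca_n.\tag{9}$$
So it suffices to bound $a_n$.

Let $m$ be a large integer, and choose $Z$ with $m(2/3)^{Z-9}<1/3$. For $N\ge Z$ put
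$$y=y_N,\qquad y_*=y_{N-8},\qquad w=w_{N-Z},\qquad b=\max(a_{N-8},a_{N-Z}).$$
Below, $C$ is independent of $m$, $Z$ and $N$.

Let $yv$ be a return word of $y$ in $M$, and let $x\in M$ begin with $yv$. Write $x(p,q]$ for the word formed by the digits of $x$ in positions $p+1,\dots,q$. Both $w$ and $y_*$ are suffixes of $y$. Let
$$|y|=p_1<\dots<p_{m+1}\qquad\text{and}\qquad|y|=q_0<\dots<q_5$$
be the end positions of consecutive occurrences in $x$ of $w$ and of $y_*$, respectively. By (8),
$$p_{m+1}-p_1\le m|y_{N-Z+1}|<\tfrac13|y_*|\le r(y_*),\tag{10}$$
$$q_4-|y_*|\ge|y|+\tfrac13|y_*|>p_{m+1},\tag{11}$$
$$q_5-|y|\le5|y_{N-7}|\le5(\tfrac23)^7|y|<\tfrac13|y|\le|v|.\tag{12}$$

For $1\le i\le m$ define
$$J^i=\big[\,x(p_i-|w|,q_4]\,\big],\qquad I^i=\overline{\big[\,x(p_i-|w|,q_5]\,\big]}.$$
These arcs have three properties.

* *Each $J^i$ lies in $[w^+]$.* Its word begins with $w$ and contains the next occurrence of $w$. So it begins with $w^+$.
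* *The $J^i$ are pairwise disjoint.* By (11), their words end with $y_*$. If one were a prefix of another, then $y_*$ would recur after at most $p_m-p_1$ steps. This contradicts (10).
* *We have $W(I^i,J^i)\le Cb$.* By (7) and (8), $\Phi(x(0,q_4],y_*)\le24+4=28$. So $(I^i,J^i)$ is a pullback, of cost at most $28$, of one of the pairs defining $a_{N-8}$.

By (9) and Proposition 8(c), some $i$ satisfies
$$W(I^i,[w])\le Cb/\sqrt m+C(m).$$

Pull back the triple $I^i\subset J^i\subset[w]$ along the orbit of $x$ by $p_i-|w|$ steps. The chain of $J^i$ has cost at most $28$. The chain of $[w]$ has cost at most $3Z+m$. The pullback of $[w]$ is $[x(0,p_i]]\subset[y]$. The pullback of $I^i$ is $\overline{[x(0,q_5]]}$, which contains $\overline{[yv]}$ by (12). Proposition 8(b) and monotonicity give
$$W\langle yv,y\rangle\le C\eta b+\frac{Cb}{\eta\sqrt m}+C(\eta,m,Z).$$
Choose first $\eta$ small, and then $m$ large. We obtain
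$$a_N\le\tfrac12\max(a_{N-8},a_{N-Z})+C'$$
for all $N\ge Z$, with $C'$ independent of $N$. So $(a_n)$ is bounded. ∎

## 7. Fibres of persistent angles

Fix $s\in M$. Let $z_n$ be the prefix of $s$ ending at the first occurrence of $w_n$. Write $w_n^+=w_nv_n$, and put
$$J^{(n)}=[z_n],\qquad I^{(n)}=\overline{[z_nv_n]}.$$
By (6) and Propositions 8(a) and 12,
$$s\in M\cap J^{(n)}\subset[z_nv_n],\qquad W(I^{(n)},J^{(n)})\le C.\tag{13}$$
By the Criterion, $\Lambda_s$ is a point for every $s\in M$. In particular $\Lambda=\partial U$.

The angle $\theta$ need not belong to $M$, and its orbit may visit the collars so often that the cost is unbounded. The thickening was introduced for this case. It gives the following lemma, by an argument in the style of Mañé's work on expansive maps.

**Lemma 13.** There are $\rho,\delta\in(0,\varepsilon]$ with the following property. Let $Y_k$ be a domain of diameter at most $\delta$, and let $Y_j$ be a component of $g^{-1}(Y_{j+1})$ for $0\le j<k$. Suppose each $Y_j$ contains a point of $\partial U$ within $\rho$ of $F_M$. Then every $Y_j$ has diameter at most $\varepsilon$. In particular, $g$ is holomorphic on every $Y_j$.

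*Proof.* We claim that for some $N$ and $\rho$, no continuum $A$ satisfies
$$\operatorname{dist}(A,F_M)\le\rho,\qquad\operatorname{diam}A=\varepsilon,\qquad\operatorname{diam}g^i(A)\le\varepsilon\quad(1\le i\le N).$$
Otherwise, a Hausdorff limit gives a continuum of diameter $\varepsilon$ that meets some $F_t$ with $t\in M$, and whose images all have diameter at most $\varepsilon$. By definition it lies in $\Lambda_t$. But $\Lambda_t$ is a point, so the claim holds.

Choose $\delta$ so small that the conclusion holds for $j\ge k-N$, and continue by backward induction. If $\operatorname{diam}Y_j>\varepsilon$, then $Y_j$ contains a path of diameter exactly $\varepsilon$ starting within $\rho$ of $F_M$. Its next $N$ images lie in $Y_{j+1},\dots,Y_{j+N}$. This contradicts the claim. ∎

Replace $\theta$ by a late iterate. We may then assume that every $F_{\tau^j\theta}$ lies within $\rho$ of $F_M$, and that the orbit of $\theta$ stays a positive distance from $\Sigma\setminus M$.

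For large $n$, let $k$ be the first time with $\tau^k\theta\in I^{(n)}$. Pull back the pair $(I^{(n)},J^{(n)})$ along the orbit of $\theta$ to pairs $(I_j,J_j)$, $0\le j\le k$.

These arcs are too small to contain a point of $\Sigma\setminus M$. By (13), a point of $\Sigma\cap M$ in $J_j$ lies in the interior of $I_j$. These interiors are pairwise disjoint for $j<k$, as in (6). By Lemma 6, the map $g^k:X_0\to X(J^{(n)})$ has degree at most $(\deg g)^{\#\Sigma}$.

Intersect $X(J^{(n)})$ with the open disc of radius $\delta/2$ about the point $F_s$. Let $Y_k$ be the component of the intersection containing $\Lambda_{I^{(n)}}$. As $n\to\infty$, the set $\Lambda_{I^{(n)}}$ shrinks to $F_s$. So (4), (13) and a fixed cutoff give $\operatorname{cap}(\Lambda_{I^{(n)}},Y_k)\le C$.

Let $Y_0\subset X_0$ be the component of $g^{-k}(Y_k)$ containing $\Lambda_{I_0}$. By Lemma 13, $g^k$ is holomorphic on $Y_0$. Its degree is bounded, so
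$$\operatorname{cap}(\Lambda_{I_0},Y_0)\le C.\tag{14}$$
Hence $W(I_0,J_0)$ is bounded independently of $n$. By the Criterion, $F_\theta$ is a point.

Every angle is preperiodic, shallow or persistent. So $\Pi:\partial U\to\mathbb T$ is a continuous bijection, and **$\partial U$ is a Jordan curve.**

## 8. The boundary has zero area

In [YZ], following Shen [Sh], branched maps of bounded geometry at small scales rule out invariant line fields. Here they rule out density points.

**Lemma 14.** Let $x\in\partial U$. Suppose there are nondegenerate continua $x\in E_k\subset\Lambda$ with diameters tending to zero, and conformal discs $E_k\subset V_k\subset\mathbb C$ with $\operatorname{cap}(E_k,V_k)$ bounded. Let $h_k$ be iterates of $g$ that are holomorphic and of uniformly bounded valence on $V_k$. Assume that either

(i) $\operatorname{diam}h_k(E_k)$ is bounded below, or

(ii) each $h_k$ has a critical point in $E_k$ and is injective on $V_k\cap\partial U$.

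Then $x$ is not a Lebesgue density point of $\partial U$.

*Proof.* Put $r_k=\operatorname{diam}E_k$ and
$$H_k(z)=\frac{h_k(x+r_kz)-h_k(x)}{\operatorname{diam}h_k(E_k)}.$$
Along a subsequence, $(E_k-x)/r_k$ converges to a continuum $E$ of diameter $1$. By Teichmüller's estimate, the $H_k$ are defined on a fixed bounded connected neighbourhood $V$ of $E$.

Since their valence is bounded, Montel's theorem on quasi-normal families applies. A subsequence either converges locally uniformly on $V$, or tends to $\infty$ locally uniformly off a finite set. The second alternative is impossible, because $|H_k|\le1$ on $(E_k-x)/r_k$. The limit $H$ is nonconstant, since $\operatorname{diam}H(E)=1$.

Suppose $x$ is a density point. Then the sets $T_k=V\cap(\partial U-x)/r_k$ have asymptotically full measure in $V$.

In case (i), it follows that $H(V)$ lies in an affine copy of $\partial U$. This is impossible, since $H$ is open.

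In case (ii), $H$ has a critical point. So some disc has two inverse branches of $H$ with disjoint images. For large $k$, the map $H_k$ has two nearby inverse branches over a slightly smaller disc. Each sends most of that disc into $T_k$. Hence $H_k$ is not injective on $T_k$, a contradiction. ∎

The points of $\partial U$ that are not density points form a null set, and so do their iterated preimages in $\partial U$. The preperiodic angles are countable. So it suffices to apply Lemma 14 to some iterate of each non-preperiodic angle $\theta$. Write $F_\theta=\{x\}$.

**Shallow angles.** Take a chain as in the definition, and put $Y_n=X(J)$. Working backwards, let $Y_j'$ be the component of $g^{-1}(Y_{j+1})$ containing $\Lambda_{I_j}$. Let $Y_j$ be the component of $Y'_j\setminus S_0$ containing $\Lambda_{I_j}$.

Since $\partial U$ is a Jordan curve, $S_0$ consists of two discs, which contain $\Delta_0$ and $\Delta_\infty$. Both meet the complement of $Y_j'\subset X_j$. So all these domains are conformal discs. Let $d_j$ be the degree of $X_j\to X_{j+1}$. Both parts of Lemma 7, with $h$ the identity of $Y_j'$, give
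$$\operatorname{cap}(\Lambda_{I_j},Y_j)\le d_j\operatorname{cap}(\Lambda_{I_{j+1}},Y_{j+1})+C\nu(J_j).$$
Since $\prod d_j\le D(L)$ and $\sum\nu(J_j)\le L$, the capacity $\operatorname{cap}(\Lambda_{I_0},Y_0)$ is bounded. The map $g^n$ is holomorphic on $Y_0$ and has bounded valence. As $|I|\ge c$, case (i) applies.

**Persistent angles, with no critical point in $F_M$.** Take the late iterate of §7. By Lemma 13 and the choice of $\varepsilon$, the disc of radius $\delta/2$ about $g^k(x)$ pulls back conformally along the orbit of $x$. Let $I$ be a closed arc about $\tau^k\theta$ of fixed length, so small that $\Lambda_I$ lies in the concentric disc of radius $\delta/4$. Case (i) applies to the pullbacks $\Lambda_{I_0}$.

**Persistent angles, with a critical point in $F_M$.** In §7, choose $s$ so that $F_s$ is this critical point. Use the pairs $\Lambda_{I_0}\subset Y_0$ of (14) and the iterates $g^{k+1}$. These are holomorphic on $Y_0$, have bounded valence, and have a critical point in $\Lambda_{I_0}$. They are injective on $Y_0\cap\partial U\subset\Lambda_{J_0}$, because $\tau^{k+1}$ is injective on $J_0$. Case (ii) applies.

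This completes the proof of Theorem 2. ∎

## 9. Proofs of Theorem 1 and Corollary 3

*Proof of Theorem 1.* An iterate of $f$ maps a bounded Fatou component properly onto a bounded Fatou component, because it sends the boundary into the Julia set. If $U$ has period $p$, Theorem 2 therefore applies to $f^p$.

In general, $f^k:U\to V$ is proper for some $k$, where $V$ is periodic and hence a Jordan domain. The iterates of $f$ are uniformly bounded on the filled closure of $U$. By Montel's theorem, $U$ is a component of the interior of that set. In particular, $U$ is simply connected.

In Riemann coordinates, $f^k:U\to V$ is a finite Blaschke product. So $f^k$ maps each prime end impression of $U$ to a point, and each impression is therefore a point. Thus the Riemann map of $U$ extends continuously to $\overline{\mathbb D}$. The extension is injective by the argument in Step 1 of Lemma 4. Finally, $\partial U\subset f^{-k}(\partial V)$ has zero area. ∎

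*Proof of Corollary 3.* (a) If $U$ is bounded, apply Theorem 1. If $U$ is unbounded, then $\hat{\mathbb C}\setminus U$ is not locally connected at any finite point of $\partial U$. This is [BFR, Theorem 2.6], which rests on work of Baker and Weinreich.

(b) The condition is necessary by the Jordan curve theorem. If it holds, conjugate so that $\infty\notin\overline U$. Then $K=\overline U$. The return map sends $K$ into itself, so it is holomorphic near $K$. Theorem 2 applies. ∎
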